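\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title{\bf\Large Counterexamples to Tur\'an's Conjecture for Complete $3$-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tur\'an conjectured that the complete $3$-graph $K_t^3$ has Tur\'an density $1-4/(t-1)^2$ for every $t\ge 4$. The case $t=4$ is his Tetrahedron Conjecture. We disprove the conjecture for every $t\ge 7$; in particular, $\pi(K_7^3)>8/9$. We also show that it predicts the wrong leading constant as $t$ grows: $\pi(K_t^3)>1-3.99/(t-1)^2$ for every $t\ge 100$. As a consequence, Tur\'an's multipartite construction, which is extremal for $K_5^3$ in the $\ell_2$-norm, is not extremal in that norm for large cliques.

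The main ingredient is an operation that joins two $3$-graphs of the conjectured density through a small set of new vertices. It improves the density when one of the two is a suitable blow-up of the affine plane of order three. The proofs are elementary and use no computer calculations.
\end{abstract}

\section{Introduction}\label{SEC:Introduction}

A \emph{$3$-graph} $\mathcal H$ is a family of triples, called edges, from a finite vertex set $V(\mathcal H)$. We write $|\mathcal H|$ for its number of edges, and use the same notation for graphs. Let $K_t^3$ be the $3$-graph formed by all triples of a $t$-set. The largest number of edges in an $n$-vertex $3$-graph with no copy of $K_t^3$ is the \emph{Tur\'an number} $\mathrm{ex}(n,K_t^3)$. By averaging, $\mathrm{ex}(n,K_t^3)/\binom n3$ is non-increasing in $n$, and its limit $\pi(K_t^3)$ is the \emph{Tur\'an density} of $K_t^3$.

Tur\'an~\cite{Tur41} posed the problem of finding these numbers in 1941, in the paper where he solved the analogous problem for graphs. The value of $\pi(K_t^3)$ is not known for any $t\ge4$. The expected answer has been the following; see~\cite{Tur61} and the surveys~\cite{Sid95,Kee11}.

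\begin{conjecture}[Tur\'an]\label{CONJ:Turan}
For every $t\ge 4$, we have $\pi(K_t^3)=1-\dfrac{4}{(t-1)^2}$.
\end{conjecture}

For $t=2k+1$, this density is attained by the $3$-graph $\mathbb B_{n,k}$, obtained by splitting $n$ vertices into $k$ parts as evenly as possible and taking every triple that does not lie inside a part. A cyclic construction, which we recall in Section~\ref{SUBSEC:cyclic}, attains it for every $t$ (see~\cite{Sid81,Sid95}). Many other constructions have the same density. They include those of Brown~\cite{Bro83}, Kostochka~\cite{Kos82} and Fon-der-Flaass~\cite{Fon88} for $t=4$, and those of Keevash and Mubayi for general $t$ (see~\cite{Kee11}). For $t=5$ and odd $n\ge 9$, it is known that $\mathbb B_{n,2}$ is not exactly extremal, the first example being the complement of the affine plane of order three (see~\cite{Sid95,BHS22}). These improvements affect only lower-order terms.

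In the other direction, de Caen~\cite{Caen83} proved that $\pi(K_t^3)\le 1-1/\binom{t-1}{2}$. Flag algebras give better bounds for small $t$. For example, Jeong--Park--Im--Lee--Yang~\cite{JPILY26} recently obtained $\pi(K_4^3)\le 0.557789$; bounds for $t=5,6$ are listed in~\cite{BCL22a}.

Further support for Conjecture~\ref{CONJ:Turan} has come from changing the objective function. For a real number $p\ge1$, put
\begin{align*}
\norm{\mathcal H}_p\coloneqq\sum_{e\in\binom{V(\mathcal H)}{2}} d_{\mathcal H}(e)^p,
\end{align*}
where $d_{\mathcal H}(e)$ counts the edges containing the pair $e$. Tur\'an's problem is the case $p=1$. Balogh--Clemen--Lidick\'y~\cite{BCL22b} proved that for $p=2$, Tur\'an's constructions for $K_4^3$ and $K_5^3$ are asymptotically optimal. For large $n$, they are in fact the only extremal $3$-graphs. This was shown for $K_4^3$ by Bodn\'ar et al.~\cite{BCD25}, and for $K_5^3$ by Chen--Deng--Hou--Liu--Zhang~\cite{CDHLZ26}.

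Our main result is that Conjecture~\ref{CONJ:Turan} fails for all but at most three values of $t$.

\begin{theorem}\label{THM:main}
For every $t\ge 7$,
\begin{align*}
\pi(K_t^3)>1-\frac{4}{(t-1)^2}+\frac{1}{1100\,t^3}.
\end{align*}
Moreover, $\pi(K_7^3)\ge 1-3814021/325^3>0.888895>8/9$.
\end{theorem}

A second construction gives a larger gain for large cliques. It shows that the conjectured value of $1-\pi(K_t^3)$ is off by a factor bounded away from one.

\begin{theorem}\label{THM:large}
For every $t\ge 100$, we have $\pi(K_t^3)>1-\dfrac{3.99}{(t-1)^2}$.
\end{theorem}

It follows that the $\ell_2$-norm theorem for $K_5^3$ does not extend to all odd cliques, and that no other fixed $\ell_p$-norm admits such an extension.

\begin{corollary}\label{COR:Lp}
Let $p\ge1$ be a real number and let $k\ge 200p$ be an integer. There exists $\delta>0$ such that, for all large $n$, some $n$-vertex $K_{2k+1}^3$-free $3$-graph $\mathcal H$ satisfies $\norm{\mathcal H}_p\ge(1+\delta)\norm{\mathbb B_{n,k}}_p$.
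\end{corollary}

Our results do not decide the cases $t\in\{4,5,6\}$. In particular, the Tetrahedron Conjecture remains open.

Section~\ref{SEC:barriers} introduces the joining operation (Lemma~\ref{LEMMA:join}) and the two $3$-graphs to which we apply it. Both come from known families: one is the cyclic construction, and the other is of the type studied by Bluskov--de Heer--Sidorenko~\cite{BHS22}. Theorem~\ref{THM:main} is deduced in Section~\ref{SEC:proof-main}. Section~\ref{SEC:proof-large} contains the second construction and the proofs of Theorem~\ref{THM:large} and Corollary~\ref{COR:Lp}. The remaining questions are discussed in Section~\ref{SEC:Remarks}.

\section{Barriers in $3$-graphs with bounded independence number}\label{SEC:barriers}

From now on we work with complements. A vertex set is \emph{independent} in a $3$-graph $\mathcal G$ if it contains no edge, and $\alpha(\mathcal G)$ is the largest size of such a set. The complement of $\mathcal G$ is $K_{a+1}^3$-free exactly when $\alpha(\mathcal G)\le a$. For $a\ge2$, let
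\begin{align*}
\tau(a)\coloneqq 1-\pi(K_{a+1}^3)
=\lim_{n\to\infty}\frac{6}{n^3}\,\min\big\{|\mathcal G|\colon |V(\mathcal G)|=n,\ \alpha(\mathcal G)\le a\big\}.
\end{align*}
In this notation, Conjecture~\ref{CONJ:Turan} says that $\tau(a)=4/a^2$.

\begin{definition}\label{DEF:barrier}
Let $\mathcal G$ be a $3$-graph with $\alpha(\mathcal G)\le a$. An \emph{$a$-barrier} of $\mathcal G$ is a pair $(P,G)$, where $P\subseteq V(\mathcal G)$ and $G$ is a graph on $V(\mathcal G)\setminus P$, such that every independent $a$-set of $\mathcal G$ contains a vertex of $P$ or an edge of $G$.
\end{definition}

This section proves three lemmas. The first uses a barrier in each of two $3$-graphs to add vertices to their union while keeping the bound on the independence number.

\begin{lemma}\label{LEMMA:join}
For $i\in\{1,2\}$, let $\mathcal G_i$ be a $3$-graph on $n_i$ vertices with $\alpha(\mathcal G_i)\le a_i$, and let $(P_i,G_i)$ be an $a_i$-barrier of $\mathcal G_i$. Then for every integer $u\ge0$ there is a $3$-graph $\mathcal G$ on $n_1+n_2+u$ vertices with $\alpha(\mathcal G)\le a_1+a_2$ and
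\begin{align*}
|\mathcal G|=|\mathcal G_1|+|\mathcal G_2|+u\big(|G_1|+|G_2|+|P_1||P_2|\big)+\binom u2\big(|P_1|+|P_2|\big)+\binom u3 .
\end{align*}
\end{lemma}

The other two lemmas supply the pieces.

\begin{lemma}\label{LEMMA:grid}
For every integer $s\ge1$ there is a $3$-graph $\mathcal G_1$ on $36s$ vertices, with $\alpha(\mathcal G_1)\le4$ and $|\mathcal G_1|\le 1944s^3$, that has a $4$-barrier $(P_1,G_1)$ with
\begin{align*}
|P_1|=4s\quad\text{and}\quad |G_1|\le 96s^2.
\end{align*}
\end{lemma}

\begin{lemma}\label{LEMMA:cyclic}
For all integers $s\ge1$ and $m\ge2$ there is a $3$-graph $\mathcal G_2$ on $9ms$ vertices, with $\alpha(\mathcal G_2)\le m$ and $|\mathcal G_2|\le 486ms^3$, that has an $m$-barrier $(P_2,G_2)$ with
\begin{align*}
|P_2|=14s\quad\text{and}\quad |G_2|\le 8s^2.
\end{align*}
\end{lemma}

These numbers already show where the gain comes from. The disjoint union of $\mathcal G_1$ and $\mathcal G_2$ has the conjectured density, and its average degree is $(162+o(1))s^2$. A new vertex lies in at most
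\begin{align}\label{equ:160}
|G_1|+|G_2|+|P_1||P_2|\le(96+8+56)s^2=160s^2
\end{align}
edges with two old vertices. Adding a small positive proportion of new vertices will therefore lower the density.

\subsection{Proof of Lemma~\ref{LEMMA:join}}\label{SUBSEC:join}

\begin{proof}[Proof of Lemma~\ref{LEMMA:join}]
Start with the vertex-disjoint union of $\mathcal G_1$ and $\mathcal G_2$, add a set $U$ of $u$ new vertices, and add the following edges:
\begin{enumerate}[label=(\roman*)]
\item\label{edge:link} all triples $\{x\}\cup e$ with $x\in U$ and $e\in G_1\cup G_2$;
\item\label{edge:cross} all triples with one vertex in each of $U$, $P_1$ and $P_2$;
\item\label{edge:double} all triples in $U\cup P_1\cup P_2$ with at least two vertices in $U$.
\end{enumerate}
The resulting $3$-graph $\mathcal G$ has the stated number of edges.

Let $I$ be independent in $\mathcal G$, and put $I_i\coloneqq I\cap V(\mathcal G_i)$. Then $|I_i|\le a_i$, so we are done if $I\cap U=\emptyset$. Suppose that $I$ meets $U$. By~\ref{edge:link}, the set $I_i$ contains no edge of $G_i$. The definition of a barrier now gives, for $i\in\{1,2\}$,
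\begin{align}\label{equ:barrier}
|I_i|\le a_i-1\quad\text{whenever}\quad I\cap P_i=\emptyset .
\end{align}
By~\ref{edge:double}, we have $|I\cap U|\le2$. If $|I\cap U|=1$, then $I$ avoids at least one of $P_1$ and $P_2$, by~\ref{edge:cross}. If $|I\cap U|=2$, then $I$ avoids both, by~\ref{edge:double}. In either case \eqref{equ:barrier} yields $|I_1|+|I_2|\le a_1+a_2-|I\cap U|$. Hence $|I|\le a_1+a_2$.
\end{proof}

\subsection{Proof of Lemma~\ref{LEMMA:grid}}\label{SUBSEC:grid}

Call three vertices of a graph $F$ \emph{homogeneous} if they are pairwise adjacent or pairwise nonadjacent. Let $\mathbb T(F)$ be the $3$-graph on $V(F)$ formed by the homogeneous triples. Part~\ref{FACT:homog-a} of the next fact is~\cite[Proposition~1]{BHS22}, and part~\ref{FACT:homog-b} is Goodman's formula~\cite{Goo59}.

\begin{fact}\label{FACT:homog}
Let $F$ be a graph on $n$ vertices.
\begin{enumerate}[label=(\roman*)]
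\item\label{FACT:homog-a} If $F$ has no induced $5$-cycle, then $\alpha(\mathbb T(F))\le4$.
\item\label{FACT:homog-b} We have $|\mathbb T(F)|=\binom n3-\frac12\sum_{v}d_F(v)\big(n-1-d_F(v)\big)$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Fact~\ref{FACT:homog}]
A graph in which some vertex has three neighbors or three non-neighbors contains a homogeneous triple. So a $5$-vertex graph with no homogeneous triple is $2$-regular, that is, a $5$-cycle. This gives~\ref{FACT:homog-a}. For~\ref{FACT:homog-b}, count the vertices of a triple that are adjacent to exactly one of the other two. A homogeneous triple has no such vertex, and every other triple has two.
\end{proof}

Let $Q\coloneqq\{1,2,3\}^2$, viewed as the cells of a $3\times3$ grid. Let $\Gamma$ be the graph on $Q$ in which two distinct cells are adjacent if they share a row or a column. The $3$-graph
\begin{align*}
\mathbb A\coloneqq\mathbb T(\Gamma)
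\end{align*}
has $12$ edges: three rows, three columns and six transversals. These are the lines of the affine plane of order three.

Define a graph $R_s$ on $36s$ vertices as follows. Replace each cell $q\in Q$ by a \emph{block} $W_q$ of $4s$ vertices, which induces the disjoint union of two cliques of size $2s$. For distinct cells $q,q'$, put all edges between $W_q$ and $W_{q'}$ if $q$ and $q'$ are adjacent in $\Gamma$, and none otherwise. The approach of building regular graphs without induced $5$-cycles from smaller regular graphs is that of~\cite{BHS22}; the additional property we need is the barrier.

\begin{lemma}\label{LEMMA:no-C5}
Neither $\Gamma$ nor $R_s$ has an induced $5$-cycle. Consequently, $\alpha(\mathbb A)\le4$ and $\alpha(\mathbb T(R_s))\le4$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LEMMA:no-C5}]
Each edge of $\Gamma$ is horizontal or vertical, and two incident edges of the same kind lie in a triangle. The two kinds would therefore alternate along an induced $5$-cycle, which is impossible as $5$ is odd.

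Suppose that $S$ induces a $5$-cycle in $R_s$. Then $S$ contains no homogeneous triple. By the first paragraph, its vertices do not lie in five different blocks, so $S'\coloneqq S\cap W_q$ has at least two vertices for some $q$. Also $S'\ne S$, because any five vertices of a block contain a triangle. Each vertex of $S\setminus S'$ is adjacent to all of $S'$ or to none of it. Since the $5$-cycle and its complement are both connected, some $y\in S\setminus S'$ is adjacent to all of $S'$, and some $y'\in S\setminus S'$ is adjacent to none of $S'$. Two vertices of $S'$ now form a homogeneous triple with $y$ if they are adjacent, and with $y'$ if they are not. This is a contradiction.

The last assertion follows from Fact~\ref{FACT:homog}~\ref{FACT:homog-a}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LEMMA:grid}]
Let $\mathcal G_1\coloneqq\mathbb T(R_s)$. By Lemma~\ref{LEMMA:no-C5}, we have $\alpha(\mathcal G_1)\le4$. Every vertex of $R_s$ has $16s+(2s-1)=18s-1$ neighbors and $18s$ non-neighbors. So Fact~\ref{FACT:homog}~\ref{FACT:homog-b} gives
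\begin{align*}
|\mathcal G_1|=\binom{36s}{3}-(18s)^2(18s-1)=2\binom{18s}{3}\le1944s^3.
\end{align*}
Writing $W_{ij}$ for $W_{(i,j)}$, let
\begin{align*}
P_1\coloneqq W_{11},\qquad
Y\coloneqq W_{12}\cup W_{13}\cup W_{21}\cup W_{31},\qquad
Z\coloneqq W_{22}\cup W_{23}\cup W_{32}\cup W_{33}.
\end{align*}
In $R_s$, each vertex of $P_1$ is adjacent to all of $Y$ and to none of $Z$. Let $G_1$ consist of the pairs in $Y$ that are adjacent in $R_s$, together with the pairs in $Z$ that are nonadjacent in $R_s$.

To see that $(P_1,G_1)$ is a $4$-barrier, let $I$ be an independent $4$-set of $\mathcal G_1$ that avoids $P_1$, and pick any $x\in P_1$. The $5$-set $I\cup\{x\}$ contains a homogeneous triple. This triple contains $x$, since $I$ is independent. Its other two vertices then form an edge of $G_1$ inside $I$.

It remains to count the edges of $G_1$. An adjacent pair in $Y$ joins $W_{12}$ to $W_{13}$, joins $W_{21}$ to $W_{31}$, or lies in one of eight cliques of size $2s$. A nonadjacent pair in $Z$ joins $W_{22}$ to $W_{33}$, joins $W_{23}$ to $W_{32}$, or joins the two cliques in one of four blocks. Therefore,
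\begin{equation*}
|G_1|=\left(2(4s)^2+8\binom{2s}{2}\right)+\Big(2(4s)^2+4(2s)^2\Big)\le48s^2+48s^2=96s^2.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Lemma~\ref{LEMMA:cyclic}}\label{SUBSEC:cyclic}

Here we use the classical cyclic construction~\cite{Sid81,Sid95}. For $m=2$ it is a complete $3$-graph, and for $m=3$ it is the complement of Tur\'an's tetrahedron-free $3$-graph.

\begin{proof}[Proof of Lemma~\ref{LEMMA:cyclic}]
Let $V_1,\dots,V_m$ be disjoint sets of size $9s$, with indices modulo $m$. A triple is an edge of $\mathcal G_2$ if, for some $i$, it lies in $V_i\cup V_{i+1}$ and has at least two vertices in $V_i$. Then
\begin{align*}
|\mathcal G_2|=m\left(\binom{9s}{3}+9s\binom{9s}{2}\right)\le486ms^3.
\end{align*}
Let $I$ be independent in $\mathcal G_2$. It has at most two vertices in each part. For $j\in\{0,2\}$, let $D_j\coloneqq\{i\colon|I\cap V_i|=j\}$. Then
\begin{align}\label{equ:cyclic}
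|I|=m+|D_2|-|D_0|.
\end{align}
The map $i\mapsto i+1$ is an injection from $D_2$ to $D_0$, so $|I|\le m$.

Now fix $X\subseteq V_1$ with $|X|=4s$, and let $P_2\coloneqq(V_1\cup V_2)\setminus X$ and $G_2\coloneqq\binom X2$. Then $|P_2|=14s$ and $|G_2|\le8s^2$. Suppose that $I$ avoids $P_2$ and contains no edge of $G_2$. Then $I\cap V_2=\emptyset$ and $|I\cap V_1|\le1$. Thus $2\in D_0$ and $1\notin D_2$, so the injection is not onto. By~\eqref{equ:cyclic}, we get $|I|\le m-1$. Hence $(P_2,G_2)$ is an $m$-barrier.
\end{proof}

Letting $s\to\infty$ in Lemma~\ref{LEMMA:cyclic} also recovers the known bound
\begin{align}\label{equ:classical}
\tau(m)\le 4/m^2\quad\text{for all } m\ge2.
\end{align}

\section{Proof of Theorem~\ref{THM:main}}\label{SEC:proof-main}

\begin{proof}[Proof of Theorem~\ref{THM:main}]
Let $t\ge7$, $a\coloneqq t-1$ and $m\coloneqq a-4\ge2$. Fix a rational number $\varepsilon\in(0,1)$, and let $s$ be a positive integer for which $u\coloneqq\varepsilon s$ is an integer. Apply Lemma~\ref{LEMMA:join} to the $3$-graphs and barriers from Lemmas~\ref{LEMMA:grid} and~\ref{LEMMA:cyclic}. This gives a $3$-graph $\mathcal G$ on $(9a+\varepsilon)s$ vertices with $\alpha(\mathcal G)\le a$. We have $|\mathcal G_1|+|\mathcal G_2|\le486as^3$ and $|P_1|+|P_2|=18s$. Together with~\eqref{equ:160}, this shows that
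\begin{align*}
|\mathcal G|\le\left(486a+160\varepsilon+9\varepsilon^2+\frac{\varepsilon^3}{6}\right)s^3.
\end{align*}
Letting $s\to\infty$, we obtain
\begin{align}\label{equ:tau-bound}
\tau(a)\le\frac{2916a+960\varepsilon+54\varepsilon^2+\varepsilon^3}{(9a+\varepsilon)^3}.
\end{align}
Since $\frac{4}{a^2}(9a+\varepsilon)^3\ge2916a+972\varepsilon$, it follows that
\begin{align*}
\frac4{a^2}-\tau(a)\ge\frac{12\varepsilon-54\varepsilon^2-\varepsilon^3}{(9a+\varepsilon)^3}.
\end{align*}
For $\varepsilon=1/9$, the numerator is $485/729$ and the denominator is less than $729t^3$. As $485\cdot1100>729^2$, the first assertion follows.

For $t=7$, substituting $a=6$ and $\varepsilon=1/6$ into~\eqref{equ:tau-bound} gives
\begin{equation*}
\tau(6)\le\frac{3814021}{325^3}=\frac19-\frac{1936}{9\cdot325^3}<0.111105,
\end{equation*}
which is the second assertion.
\end{proof}

\section{Proof of Theorem~\ref{THM:large}}\label{SEC:proof-large}

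\subsection{Preliminaries}

We use the following standard observation on disjoint unions.

\begin{fact}\label{FACT:union}
Let $a,b\ge2$ be integers and let $x,y>0$. If $\tau(a)\le x^{-2}$ and $\tau(b)\le y^{-2}$, then $\tau(a+b)\le(x+y)^{-2}$.
\end{fact}

\begin{proof}[Proof of Fact~\ref{FACT:union}]
Take $3$-graphs on $\lfloor xn\rfloor$ and $\lfloor yn\rfloor$ vertices, with independence numbers at most $a$ and $b$ respectively, and with as few edges as possible. Their disjoint union has independence number at most $a+b$. It has $(x+y+o(1))n$ vertices and at most $(x+y+o(1))n^3/6$ edges.
\end{proof}

\subsection{Two key lemmas}

In the second construction the vertices are ordered and each has two colors. The edges are chosen so that the vertices of any independent set can be represented by distinct colors. Ordered vertex sets are also used in the constructions for $K_4^3$ in~\cite{Kos82,Fon88}.

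Let $C$ be a finite set disjoint from the grid $Q$, and let $[n]\coloneqq\{1,\dots,n\}$. Let $f\colon[n]\to C\cup Q$ and $g\colon[n]\to C$ be maps such that $f(i)\ne g(i)$ for every $i$. For $i\in[n]$, put
\begin{align*}
A_i&\coloneqq\{j\in[n]\colon j<i \text{ and } f(j)=f(i)\},\\
B_i&\coloneqq\{j\in[n]\colon f(j)=g(i)\}\cup\{j\in[n]\colon j>i\text{ and } g(j)=g(i)\}.
\end{align*}
Because $f(i)\ne g(i)$, the sets $\{i\}$, $A_i$ and $B_i$ are pairwise disjoint. Let $\mathbb G(f,g)$ be the $3$-graph on $[n]$ with the following edges:
\begin{enumerate}[label=(\alph*)]
\item\label{edge:order} all triples $\{i,j,k\}$ with $j\in A_i$ and $k\in B_i$;
\item\label{edge:plane} all triples whose image under $f$ is an edge of $\mathbb A$.
\end{enumerate}
If $C=\mathbb Z_m$, the colors in $Q$ are not used, and $g=f+1$, then this is the cyclic construction. The next lemma shows that the nine colors in $Q$ raise the bound on the independence number by only four.

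\begin{lemma}\label{LEMMA:colors}
We have $\alpha(\mathbb G(f,g))\le|C|+4$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LEMMA:colors}]
Let $I$ be an independent set. Put $I_1\coloneqq\{i\in I\colon I\cap A_i=\emptyset\}$ and $I_2\coloneqq I\setminus I_1$. By~\ref{edge:order}, we have $I\cap B_i=\emptyset$ for every $i\in I_2$.

Define $\varphi\colon I\to C\cup Q$ to be $f$ on $I_1$ and $g$ on $I_2$. Suppose that $\varphi(i)=\varphi(j)$ for distinct $i,j\in I$. Up to exchanging $i$ and $j$, there are three cases.
\begin{itemize}
\item If $i,j\in I_1$ and $j<i$, then $j\in I\cap A_i$.
\item If $i,j\in I_2$ and $j>i$, then $j\in I\cap B_i$.
\item If $i\in I_2$ and $j\in I_1$, then $f(j)=g(i)$, so $j\in I\cap B_i$.
\end{itemize}
Each case is a contradiction, so $\varphi$ is injective.

Since $g$ takes values in $C$, we have $\varphi(I)\cap Q\subseteq f(I)$. By~\ref{edge:plane}, this set is independent in $\mathbb A$, so it has at most four elements by Lemma~\ref{LEMMA:no-C5}. Hence $|I|=|\varphi(I)|\le|C|+4$.
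\end{proof}

\begin{lemma}\label{LEMMA:25}
We have $\tau(25)\le\dfrac{5759}{903168}<\dfrac{3.9853}{25^2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LEMMA:25}]
Let $|C|=21$ and $n=48s$, where $s$ is a positive integer. Choose the pairs $(f(i),g(i))$ at random, independently for different $i$, as follows. If $i\le30s$, then $f(i)$ is uniform on the $30$ colors of $C\cup Q$. If $i>30s$, then $f(i)$ is uniform on $C$. Given $f(i)$, the color $g(i)$ is uniform on $C\setminus\{f(i)\}$. By symmetry, each $g(i)$ is uniformly distributed on $C$. Lemma~\ref{LEMMA:colors} shows that $\alpha(\mathbb G(f,g))\le25$ for every outcome.

Fix $i$, and condition on any possible value of $(f(i),g(i))$. The expected size of $A_i$ is at most
\begin{align*}
\frac{i}{30}\quad\text{if } i\le30s,
\qquad\text{and}\qquad
\frac{30s}{30}+\frac{i-30s}{21}=\frac{i-9s}{21}\quad\text{if } i>30s.
\end{align*}
The expected size of $B_i$ is at most
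\begin{align*}
\frac{30s}{30}+\frac{18s}{21}+\frac{48s-i}{21}=\frac{87s-i}{21}.
\end{align*}
Under this conditioning, the events $j\in A_i$ and $k\in B_i$ are independent for $j\ne k$, and they cannot both occur for $j=k$. So the expectation of $|A_i||B_i|$ is at most the product of the two bounds above. Summing over $i$, the expected number of edges of type~\ref{edge:order} is at most
\begin{align*}
\left(\int_0^{30}\frac{z(87-z)}{630}\,dz+\int_{30}^{48}\frac{(z-9)(87-z)}{441}\,dz\right)s^3+O(s^2)
=\left(\frac{335}{7}+\frac{2826}{49}\right)s^3+O(s^2).
\end{align*}
The expected number of edges of type~\ref{edge:plane} is $\binom{30s}{3}\cdot12\cdot3!/30^3\le12s^3$. Therefore some outcome satisfies
\begin{align*}
|\mathbb G(f,g)|\le\left(\frac{335}{7}+\frac{2826}{49}+12\right)s^3+O(s^2)=\frac{5759}{49}s^3+O(s^2).
\end{align*}
Multiplying by $6/(48s)^3$ and letting $s\to\infty$ completes the proof.
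\end{proof}

\subsection{Proofs of Theorem~\ref{THM:large} and Corollary~\ref{COR:Lp}}

\begin{proof}[Proof of Theorem~\ref{THM:large}]
Let $a\coloneqq t-1\ge99$, and write $a=25q+r$ with integers $q\ge1$ and $2\le r\le26$. Since $3.9853<0.5009^{-2}$, Lemma~\ref{LEMMA:25} gives $\tau(25)\le(0.5009\cdot25)^{-2}$. By~\eqref{equ:classical}, we have $\tau(r)\le(0.5r)^{-2}$. Applying Fact~\ref{FACT:union} $q$ times, we get $\tau(a)\le x^{-2}$, where
\begin{align*}
x\coloneqq0.5009(a-r)+0.5r\ge0.5009a-0.0234\ge0.50066a.
\end{align*}
As $0.50066^{-2}<3.99$, it follows that $\tau(a)<3.99/a^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:Lp}]
In $\mathbb B_{n,k}$, a pair inside a part lies in $(1-1/k)n+O(1)$ edges, and every other pair lies in $n-2$ edges. Hence $\norm{\mathbb B_{n,k}}_p=(\beta+o(1))\binom n2n^p$, where
\begin{align*}
\beta\coloneqq1-\frac1k+\frac1k\left(1-\frac1k\right)^p\le1-\frac{p}{k^2}\left(1-\frac{p}{2k}\right)\le1-\frac{399p}{400k^2}.
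\end{align*}
The first inequality uses $(1-1/k)^p\le e^{-p/k}\le1-p/k+p^2/(2k^2)$, and the second uses $k\ge200p$.

Let $\mathcal H$ be an $n$-vertex $K_{2k+1}^3$-free $3$-graph with as many edges as possible. By convexity, $\norm{\mathcal H}_p\ge\big(\pi(K_{2k+1}^3)^p-o(1)\big)\binom n2n^p$. Bernoulli's inequality and Theorem~\ref{THM:large} give
\begin{align*}
\pi(K_{2k+1}^3)^p\ge1-p\,\tau(2k)>1-\frac{399p}{400k^2}\ge\beta,
\end{align*}
and the corollary follows.
\end{proof}

\section{Concluding remarks}\label{SEC:Remarks}

Fact~\ref{FACT:union} says that $\tau(a)^{-1/2}$ is superadditive. By Fekete's lemma, the limit
\begin{align*}
c\coloneqq\lim_{t\to\infty}t^2\big(1-\pi(K_t^3)\big)
\end{align*}
exists and equals $\inf_{a\ge2}a^2\tau(a)$. Conjecture~\ref{CONJ:Turan} predicted $c=4$. De Caen's bound gives $c\ge2$, and Lemma~\ref{LEMMA:25} gives $c<3.9853$. Our parameters were chosen to keep the arithmetic short, and we have no conjecture for the value of $c$.

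The proof of Theorem~\ref{THM:main} gives a general criterion. Suppose that, for arbitrarily large $n$, there is an $n$-vertex $3$-graph with independence number at most $a$, density $4/a^2+o(1)$, and an $a$-barrier $(P,G)$ satisfying
\begin{align}\label{equ:criterion}
|P|+\sqrt{2|G|}\le(1-\eta)N,\qquad\text{where } N\coloneqq\lfloor2n/a\rfloor
\end{align}
and $\eta>0$ is fixed. The complete $3$-graph on an $N$-set $V$ has the $2$-barrier $\big(V\setminus X,\binom X2\big)$ for every $X\subseteq V$. Take $|X|=|P|$ and apply Lemma~\ref{LEMMA:join}. The old vertices have average degree $(1/2+o(1))N^2$ in the disjoint union, while a new vertex lies in at most
\begin{align*}
|G|+\frac{|P|^2}{2}+|P|(N-|P|)=\frac{N^2}{2}+|G|-\frac{(N-|P|)^2}{2}\le(1-\eta^2)\frac{N^2}{2}
\end{align*}
edges with two old vertices. As in Section~\ref{SEC:proof-main}, Conjecture~\ref{CONJ:Turan} then fails for $t=a+3$. Lemma~\ref{LEMMA:grid} verifies~\eqref{equ:criterion} for $a=4$, because $4+\sqrt{192}<18$. An example with $a=3$ would disprove the conjecture for $K_6^3$, but we have not found one. The cases $t=4$ and $t=5$ are out of reach of this criterion.

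\end{document}
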